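# Wave data on disjoint sets: uniqueness under geometric control alone, and on ergodic and Anosov manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Waves are generated in an open subset $\mathcal S$ of a closed manifold and observed in another open subset $\mathcal R$. We prove three uniqueness theorems.

- If $\mathcal R$ satisfies the geometric control condition, finite-time data determine the manifold, the metric and all lower order terms up to gauge. The lower order terms may be non-self-adjoint and matrix valued.
- For real coefficients and infinite time, the metric is determined under an averaged subexponential lower bound on eigenfunctions. This covers every manifold with ergodic geodesic flow, with arbitrary $\mathcal S$ and $\mathcal R$.
- On Anosov manifolds the same data also determine the magnetic and electric potentials up to gauge, again with arbitrary $\mathcal S$ and $\mathcal R$.

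## 1. Introduction

### 1.1. The problem

Unless stated otherwise, manifolds are smooth, closed, connected and of dimension $n\ge2$. On $(M,g)$ consider the operator
$$P=|g|^{-1/2}(D_a+A_a)\,|g|^{1/2}g^{ab}\,(D_b+A_b)+q,\qquad D=-i\partial ,$$
acting on $\mathbb C^r$-valued functions. Here $A$ is a smooth one-form and $q$ is a smooth function, both with values in the complex $r\times r$ matrices. Every smooth first order perturbation of $-\Delta_g$ has this form. In the **real case**, $r=1$ and $A,q$ are real, so that $P=(d+iA)^*(d+iA)+q$ is self-adjoint.

Let $\mathcal S,\mathcal R\subset M$ be nonempty open sets and let $0<T\le\infty$. The source-to-solution map is
$$\Lambda^Tf=u|_{(0,T)\times\mathcal R},\qquad f\in C_0^\infty((0,T)\times\mathcal S),$$
where $(\partial_t^2+P)u=f$ and $u$ has zero Cauchy data at $t=0$.

We compare two systems $(M_j,g_j,A_j,q_j)$, $j=1,2$, with the same $r$. Their source sets are identified by a diffeomorphism, and so are their receiver sets. These identifications are not assumed to be isometries.

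The systems are **isometric** if there is an isometry $\Psi:M_1\to M_2$ extending both identifications. They are **equivalent** if, in addition, there is $\kappa\in C^\infty(M_1;GL_r(\mathbb C))$ with $\kappa=I$ on $\mathcal S\cup\mathcal R$ and
$$A_1=\kappa(\Psi^*A_2)\kappa^{-1}+i(d\kappa)\kappa^{-1},\qquad q_1=\kappa(\Psi^*q_2)\kappa^{-1}.\tag{1.1}$$
Equivalent systems have the same data. In the real case (1.1) forces $|\kappa|=1$.

### 1.2. Best previous results

**Lower order terms.** Lassas, Liu, Saksala, Shedlock and Zhao [LLSSZ] treat the real case on a known manifold. They prove that $\Lambda^{2L}$, with $L>\operatorname{diam}M$, determines $(A,q)$ up to gauge under two assumptions.

- **(A1)** Every geodesic segment of length $L$ meets $\mathcal R$. This is the geometric control condition.
- **(A2)** Every point has a neighbourhood such that, for all distinct $x,x'$ in it, some $z\in\mathcal R$ satisfies $d(z,x)<d(z,x')$.

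They leave open whether (A2) can be dropped. They also list the geometric assumptions and the symmetric form of $P$ as limitations. Related results likewise need a second geometric hypothesis besides control: convexity in the boundary problem [KKLO], and a condition on antipodal sets in the spectral problem [FK].

**The metric.** Let $P=-\Delta_g$ and $T=\infty$. Lassas, Nursultanov, Oksanen and Ylinen [LNOY] recover $(M,g)$ when the norms of all normalized eigenfunctions on one of the two sets are bounded below. The strongest result is due to Ylinen [Y]. He assumes that *every* normalized eigenfunction with eigenvalue $\omega^2>1$ satisfies
$$\|\phi\|_{L^2(\mathcal R)}\ge ce^{-C\omega a(\omega)},\qquad a>0\text{ nonincreasing},\quad \int_1^\infty \frac{a(\omega)}{\omega}\,d\omega<\infty .\tag{1.2}$$
He proves uniqueness among manifolds satisfying (1.2), and among all manifolds if the bound also holds on $\mathcal S$. He also constructs non-isometric manifolds with the same data, so some hypothesis is necessary.

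### 1.3. New results

**Theorem A.** *Suppose that every geodesic segment of length $L$ in $M_1$ meets $\mathcal R$, and let*
$$T>\frac L2+\max_{y\in M_2}d_2(y,\mathcal S).$$
*If $\Lambda_1^T=\Lambda_2^T$, then the two systems are equivalent.*

This removes (A2) from the main theorem of [LLSSZ]. Example 7.1 shows that (A2) does not follow from (A1). In addition, the manifold is unknown, control is assumed for only one system, and the coefficients may be complex matrices. In the setting of [LLSSZ], time $3L/2$ suffices in place of $2L$.

The next two theorems concern the real case and do not assume geometric control. Given a nonempty open set $V$, choose an orthonormal eigenbasis $P\phi_l=\lambda_l\phi_l$ whose members within each eigenspace are also orthogonal in $L^2(V)$. Put
$$m_l=\|\phi_l\|_{L^2(V)},\qquad \mathcal E_V(\Omega)=\sum_{\lambda_l\le\Omega^2}\log\frac1{m_l}.$$
The sum does not depend on the choice of basis. One always has $\mathcal E_V(\Omega)=O(\Omega^{n+1})$, by (5.1) below and Weyl's law. We say that $P$ is **visible from $V$** if
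$$\liminf_{\Omega\to\infty}\ \Omega^{-n-1}\mathcal E_V(\Omega)=0 .$$

**Theorem B.** *In the real case, suppose that $\Lambda_1^\infty=\Lambda_2^\infty$ and that one of the following holds:*

- *(a) $P_1$ and $P_2$ are both visible from $\mathcal R$, or both visible from $\mathcal S$;*
- *(b) $P_1$ is visible from $\mathcal R$ and from $\mathcal S$.*

*Then the two systems are isometric. Moreover, an operator $P$ is visible from $V$ in each of the following cases:*

- *(i) for every $\varepsilon>0$, the set of $l$ with $m_l<e^{-\varepsilon\sqrt{|\lambda_l|}}$ has density zero;*
- *(ii) Liouville-almost every geodesic meets $V$.*

*In particular, if the geodesic flow of $g_1$ is ergodic, then (b) holds for all $\mathcal S$ and $\mathcal R$.*

Condition (1.2) forces $a(\omega)\to0$, and hence implies (i). So Theorem B contains both uniqueness statements of [Y] quoted above. It removes the integral condition, allows exceptional eigenfunctions, and allows unknown lower order terms.

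**Theorem C.** *In the real case, suppose that the geodesic flow of $g_1$ is Anosov, for example that $g_1$ has negative sectional curvature. Let $\mathcal S$ and $\mathcal R$ be arbitrary nonempty open sets. If $\Lambda_1^\infty=\Lambda_2^\infty$, then the two systems are equivalent.*

Example 7.2 shows that Theorem A fails in dimension one. It also shows that the hypotheses of Theorem B do not suffice to determine $q$. We do not know whether ergodicity alone determines the lower order terms.

**Methods.** We use an operator $K$ intertwining $P_1$ and $P_2$, analogous to a Gel'fand–Levitan transformation operator. Under geometric control, $K$ is pseudodifferential. Unique continuation makes its kernel one-sided, while time reversal gives its symbol a parity. Together these force $K$ to be a multiplication operator.

Without control, $K$ may grow exponentially with frequency. We avoid its large singular values by a dimension count, and we replace supports by the sets where a sequence is not exponentially small.

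We use the standard calculus of pseudodifferential and Fourier integral operators [H]. The unit tangent and cotangent bundles are identified and denoted by $SM$. The geodesic flow is $\varphi_t$ and its generator is $X$.

## 2. Arrival times and distance functions

Let $\mathsf C(t)u$ be the solution of $(\partial_t^2+P)w=0$ with Cauchy data $(u,0)$. The family $\mathsf C(t)$ is even in $t$, and
$$2\mathsf C(t)\mathsf C(s)=\mathsf C(t+s)+\mathsf C(t-s).\tag{2.1}$$
By Duhamel's formula, applied to sources concentrating at time zero, $\Lambda_1^T=\Lambda_2^T$ implies
$$\mathsf C_1(t)f=\mathsf C_2(t)f\ \text{ on }\mathcal R,\qquad f\in C_0^\infty(\mathcal S),\quad |t|<T.\tag{2.2}$$

We use Tataru's unique continuation theorem [T1]. For systems with scalar principal part see [EINT, KOP].

> **(UC)** If $V$ is open and $\mathsf C(t)u=0$ on $(-s,s)\times V$, then $u=0$ on $\{d(\cdot,V)<s\}$.

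This extends to distributions $u$ by mollifying in $t$. Together with finite speed of propagation it gives
$$d(z,\operatorname{supp}u)=\inf\{|t|:(t,z)\in\operatorname{supp}\mathsf C(\cdot)u\}.\tag{2.3}$$

The next lemma is a variant of the standard reconstruction from distance functions; compare [HLOS]. For $x\in M_j$ write $r_x=d_j(\cdot,x)|_{\mathcal R}$.

**Lemma 2.1.** *On each $M_j$ the map $x\mapsto r_x$ is injective. Suppose that, for both orderings $\{i,j\}=\{1,2\}$ and every $x\in M_i$, there is a nonempty closed set $Y\subset M_j$ with $r_x=d_j(\cdot,Y)$ on $\mathcal R$. Then there is an isometry $\Psi:M_1\to M_2$ with $r_{\Psi(x)}=r_x$. It extends the identification of the receiver sets.*

*Proof.* We first show that, for $x,x'$ in the same manifold,
$$r_{x'}\ge r_x\ \text{ with equality at some }z\in\mathcal R\quad\Longrightarrow\quad x=x'.\tag{2.4}$$
We may assume $\ell=r_x(z)>0$. Let $\gamma$ be a unit speed minimizing geodesic from $z$ to $x'$. For small $s>0$ we have $d(\gamma(s),x)\le d(\gamma(s),x')=\ell-s$. Thus $\gamma|_{[0,s]}$, followed by a minimizing geodesic to $x$, is minimizing. It therefore has no corner, and $x=\gamma(\ell)=x'$. This proves (2.4) and injectivity.

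Fix $z\in\mathcal R$. Given $x\in M_i$, let $y$ be a point of the corresponding set $Y$ nearest to $z$. Then $r_y\ge r_x$, with equality at $z$. The same construction applied to $y$ gives $x'\in M_i$ with $r_{x'}\ge r_y\ge r_x$ and equality at $z$. By (2.4), $x'=x$, so $r_y=r_x$.

Hence the two continuous injections $M_j\to C_b(\mathcal R)$ have the same image. By compactness they define a homeomorphism $\Psi$ with $r_{\Psi(x)}=r_x$. It fixes each $z\in\mathcal R$, because $r_z(z)=0$.

Fix $x\in M_1$. Remove from $\mathcal R$ the points $x$ and $\Psi(x)$ and their cut loci. A nonempty open set remains. As $z$ ranges over it, the differentials at $x$ of $d_1(z,\cdot)$ fill an open subset of the unit sphere. So $n$ of these functions are coordinates near $x$. Their compositions with $\Psi^{-1}$ are the functions $d_2(z,\cdot)$, which are smooth near $\Psi(x)$. Thus $\Psi^{-1}$ is smooth, and by symmetry so is $\Psi$.

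Finally, the differentials just considered have unit length for both $g_1$ and $\Psi^*g_2$. Two quadratic forms that agree on an open cone are equal. ∎

## 3. Proof of Theorem A

### Step 1. Observability

Choose $a>L/2$, $b>\max d_2(\cdot,\mathcal S)$ and $\delta>0$ with $a+b+\delta<T$. By compactness of $SM_1$, there is an open set $\mathcal R'\Subset\mathcal R$ that still meets every geodesic segment of length $L$. We have the observability inequality of [RT, BLR]:
$$\|u\|_{L^2(M_1)}\le C\|\mathsf C_1(\cdot)u\|_{L^2((-a,a)\times\mathcal R')}.\tag{3.1}$$

We recall why it needs no symmetry of $P_1$. If $u\in H^{-1}$ and the right side is finite, propagation of singularities gives $u\in L^2$. The closed graph theorem then gives (3.1) with an extra term $C\|u\|_{H^{-1}}$. Every point is within distance $L/2<a$ of $\mathcal R'$, so by (UC) the right side of (3.1) vanishes only for $u=0$. Compactness of $L^2\subset H^{-1}$ removes the extra term.

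### Step 2. The intertwining operator

Consider finite sums
$$u_j=\sum_k\mathsf C_j(s_k)f_k,\qquad f_k\in C_0^\infty(\mathcal S),\quad|s_k|<b+\delta .$$
By (2.1) and (2.2), $\mathsf C_1(t)u_1=\mathsf C_2(t)u_2$ on $\mathcal R$ for $|t|<a$. This is a form of Blagoveščenskii's identity. The two volume densities are comparable on $\mathcal R'$, so (3.1) gives $\|u_1\|\le C\|u_2\|$.

The sums $u_2$ with all $|s_k|<b$ are dense in $L^2(M_2)$. Indeed, if $v$ is orthogonal to them, then $\mathsf C_2(s)^*v=0$ on $(-b,b)\times\mathcal S$, and (UC) for $P_2^*$ gives $v=0$. Thus $u_2\mapsto u_1$ extends to a bounded operator $K:L^2(M_2)\to L^2(M_1)$, and
$$Ku=u\ \text{ on }\mathcal R\ \text{ for all }u,\qquad Kf=f\ \text{ for } f\in C_0^\infty(\mathcal S).\tag{3.2}$$

For $|t|<\delta$, (2.1) gives $K\mathsf C_2(t)=\mathsf C_1(t)K$ on this dense subspace, and hence everywhere. The formula $\mathsf C(2t)=2\mathsf C(t)^2-I$ extends the identity to all $t$. Differentiating twice gives $KP_2=P_1K$ on $H^2$, so $K$ intertwines the resolvents.

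For a large constant $c$, let $B_j=(P_j+c)^{1/2}$. By Seeley's theorem [S], this is a classical pseudodifferential operator with principal symbol $|\xi|I$. Its inverse is a contour integral of the resolvent, so $KB_2=B_1K$. Consequently $K$ acts boundedly on the Sobolev spaces of every integer order, and hence on distributions.

Put $\mathsf U_j(t)=e^{-itB_j}$. Then $K\mathsf U_2(t)=\mathsf U_1(t)K$. Each $\mathsf U_j(t)$ is an invertible Fourier integral operator of order zero associated with the geodesic flow $\varphi_t^j$.

By (3.2) and $KP_2=P_1K$, we have $P_1=P_2$ on $\mathcal R$. In particular $g_1=g_2$ there.

### Step 3. Invertibility of $K$

Let $\rho$ be a unit covector over $\mathcal R$. Since $\mathsf U_1(-t)Ku=\mathsf U_2(-t)u$ on $\mathcal R$,
$$\varphi^1_t\rho\in \operatorname{WF}(Ku)\iff\varphi^2_t\rho\in\operatorname{WF}(u).$$
Every ray in the cotangent bundle is the wave front set of some distribution. It follows that $\varphi^1_t\rho=\varphi^1_{t'}\rho'$ implies $\varphi^2_t\rho=\varphi^2_{t'}\rho'$, for $\rho,\rho'$ over $\mathcal R$.

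Thus $\varphi^1_t\rho\mapsto\varphi^2_t\rho$ is a well-defined map. By geometric control it is defined on all of $SM_1$. Locally it equals $\varphi^2_t\circ\varphi^1_{-t}$, so its image is open and compact. Since $n\ge2$, $SM_2$ is connected, and the map is onto. Therefore every geodesic of $M_2$ meets $\mathcal R$, and by compactness it does so within a uniform time.

Step 1 now applies to $M_2$, with a possibly larger time. Since $\mathsf C_2(t)u=\mathsf C_1(t)Ku$ on $\mathcal R$ for all $t$, we obtain $\|u\|\le C\|Ku\|$. The range of $K$ contains $\mathsf C_1(t)f$ for all $t\in\mathbb R$ and $f\in C_0^\infty(\mathcal S)$, so it is dense by (UC). Hence $K$ is invertible, and $K^{-1}$ has the same properties with the indices exchanged.

### Step 4. The metric

Formula (2.3) gives
$$d_1(z,\operatorname{supp}Ku)=d_2(z,\operatorname{supp}u),\qquad z\in\mathcal R .\tag{3.3}$$
Apply this to point masses, and do the same for $K^{-1}$. Lemma 2.1 yields an isometry $\Psi$ fixing $\mathcal R$. We use it to identify both manifolds with one $(M,g)$. The source sets are dealt with at the end of the proof.

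By (3.3), for $y\in M$ and $e\in\mathbb C^r$,
$$\operatorname{supp}K(e\delta_y)\subset\Gamma_y:=\{x: d(z,x)\ge d(z,y)\text{ for all }z\in\mathcal R\}.\tag{3.4}$$

### Step 5. $K$ is pseudodifferential

For $\chi\in C_0^\infty(\mathcal R)$ we have $\chi K=\chi$. Hence
$$\mathsf U_1(-t)\chi\mathsf U_1(t)\,K=\mathsf U_1(-t)\chi\mathsf U_2(t).$$
The two flows now coincide, so both operators $\mathsf U_1(-t)\chi\mathsf U_j(t)$ are classical pseudodifferential operators of order zero. For $j=1$ the principal symbol is $(\chi\circ\varphi_t)I$.

By geometric control, we can choose $\chi\ge0$ and finitely many times $t_k$ such that $\sum_k\chi\circ\varphi_{t_k}>0$ on $SM$. Summing gives $EK=E'$, with $E,E'$ classical of order zero and $E$ elliptic. Applying a parametrix of $E$ shows that $K$ is a classical pseudodifferential operator of order zero.

### Step 6. A one-sided kernel with a parity

**Lemma 3.1.** *Let $Q$ be a classical pseudodifferential operator of order $m\in\{0,-1\}$ whose principal symbol $\sigma$ is even or odd in $\xi$. Suppose that $\operatorname{supp}Q(e\delta_y)\subset\Gamma_y$ for all $y$ and $e$. Then $\sigma$ is independent of $\xi$ if $m=0$, and $\sigma=0$ if $m=-1$.*

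*Proof.* We argue entry by entry, in normal coordinates at $y$. Near the origin, $Q\delta_y$ is a smooth function plus the inverse Fourier transform of a classical symbol $a(\xi)$ with leading term $\sigma(y,\xi)$.

As $\varepsilon\to0$, the functions $\varepsilon^ma(\xi/\varepsilon)$ converge to $\sigma(y,\xi)$. They are dominated by $C|\xi|^m$, which is locally integrable because $n+m>0$. Hence
$$\varepsilon^{n+m}(Q\delta_y)(\varepsilon\,\cdot)\longrightarrow h:=\mathcal F^{-1}\sigma(y,\cdot)\quad\text{in }\mathcal D'(\mathbb R^n).$$

Let $z\in\mathcal R\setminus\{y\}$ lie outside the cut locus of $y$, and let $\xi_z$ be the differential of $d(z,\cdot)$ at $y$. The support hypothesis gives $\operatorname{supp}h\subset\{x:\xi_z\cdot x\ge0\}$. Since $h$ is even or odd, its support is symmetric, and so lies in $\{\xi_z\cdot x=0\}$.

The covectors $\xi_z$ span $T^*_yM$. Thus $\operatorname{supp}h\subset\{0\}$, and $\sigma(y,\cdot)$ is a polynomial. Homogeneity finishes the proof. ∎

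### Step 7. The lower order terms

Let $k_0$ be the principal symbol of $K$. The principal symbol of $P_j+\Delta_g$ is $2\langle A_j,\xi\rangle$. So the terms of order one in $P_1K=KP_2$ give, on $SM$,
$$Xk_0+iA_1(v)k_0-ik_0A_2(v)=0,\qquad k_0=I\text{ over }\mathcal R.\tag{3.5}$$
The reversal $v\mapsto-v$ changes the signs of both $X$ and $A_j(v)$. Thus $k_0(x,-v)$ also solves (3.5). Every geodesic meets $\mathcal R$, so uniqueness for ordinary differential equations shows that $k_0$ is even.

By (3.4) and Lemma 3.1, $k_0=\kappa(x)$. Along each geodesic, $\det\kappa$ solves a homogeneous linear scalar equation, and it equals $1$ on $\mathcal R$. So $\kappa$ is invertible. Equation (3.5) is now the first identity in (1.1).

Put $q=q_1-\kappa q_2\kappa^{-1}$, so that $\kappa P_2\kappa^{-1}=P_1-q$. Write $K\kappa^{-1}=I+Q$, with $Q$ of order $-1$. Then $Qu=0$ on $\mathcal R$ for all $u$, and
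$$[P_1,Q]+q+Qq=0 .$$
The principal symbol $k$ of $Q$ therefore satisfies, on $SM$,
$$Xk+i[A_1(v),k]=-\tfrac i2q,\qquad k=0\text{ over }\mathcal R.$$
The function $-k(x,-v)$ solves the same problem, so $k$ is odd. By (3.4), Lemma 3.1 applies to $Q$ and gives $k=0$. Hence $q=0$, which is the second identity in (1.1).

Now $Q$ commutes with $P_1$. Thus $\mathsf C_1(t)Qu=Q\mathsf C_1(t)u$ vanishes on $\mathbb R\times\mathcal R$, and (UC) gives $Q=0$. In the original notation, $K=\kappa\Psi^*$.

Finally, $Kf=f$ for every $f\in C_0^\infty(\mathcal S)$. This shows that $\Psi$ extends the identification of the source sets and that $\kappa=I$ on $\mathcal S$. ∎

## 4. Unique continuation of exponential smallness

In this section we are in the real case, with $P\ge1$ and $B=\sqrt P$. We consider sequences of functions together with a sequence of parameters $\nu\to\infty$. The index is suppressed.

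Call a sequence $v$ **admissible** if
$$v=e^{-P/\nu}a,\qquad\|a\|_{L^2}\le e^{o(\nu)}.$$
Put $w(t)=\cos(tB)v$. By the spectral theorem and Sobolev embedding, each derivative of $w$ is bounded by $e^{o(\nu)}$, uniformly on $\mathbb R\times M$.

A sequence is **negligible** at a point if, for some $c>0$, it is $O(e^{-c\nu})$ uniformly on a fixed neighbourhood of that point. By interpolation, for $v$ and $w$ we may equivalently use the $L^2$ norm or any $C^m$ norm. Let
$$Z(v)\subset M,\qquad F(v)\subset\mathbb R\times M$$
be the closed sets where $v$ and $w$, respectively, are not negligible. The following is the analogue of (2.3).

**Proposition 4.1.** *For every admissible sequence $v$ and every $z\in M$,*
$$d(z,Z(v))=\inf\{|t|:(t,z)\in F(v)\}.$$

The idea of propagating exponential smallness at low time frequencies is due to Tataru and to Laurent and Léautaud; see [LL1]. We give a direct proof of the statement we need, starting from Tataru's Carleman estimate. That estimate is [T2, Theorem 2]; see also [LL1, §2] and [LL2, Theorem 3.4]. Together with the standard convexification of the weight, it implies the following.

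> **(Carleman estimate)** Let $\phi$ be smooth and real near $p\in\mathbb R\times M$, with $\phi(p)=0$ and $|\partial_t\phi(p)|<|d_x\phi(p)|_g$. In product coordinates $y=(t,x)$ there are a ball $\mathcal B$ centred at $p$, a real quadratic polynomial $\psi$, and constants $c_0,d_0,\epsilon,C>0$ such that
> $$\psi(p)=0,\qquad \psi\le-c_0|y-p|^2\ \text{ on }\mathcal B\cap\{\phi\le0\},$$
> and, for all $f\in C_0^\infty(\mathcal B)$ and all sufficiently large $\tau$,
> $$\|e^{-\epsilon D_t^2/(2\tau)}e^{\tau\psi}f\|\le C\|e^{\tau\psi}(\partial_t^2+P)f\|+Ce^{-d_0\tau}\big\|e^{\tau\psi}(|f|+|\nabla f|)\big\|.\tag{4.1}$$

The norms are those of $L^2(\mathbb R^{1+n})$. For $\psi$ one takes the second order Taylor polynomial of $e^{\gamma\phi}-1$, with $\gamma$ large, minus a small multiple of $|y-p|^2$.

**Lemma 4.2.** *Let $\phi$ and $p=(t_0,x_0)$ be as above, and let $v$ be admissible. If $F=F(v)$ is contained in $\{\phi\le0\}$ near $p$, then $p\notin F$.*

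*Proof.* **The cutoff.** Shrink $\mathcal B$ so that $F\cap\mathcal B\subset\{\phi\le0\}$. Choose $0\le\chi_1\in C_0^\infty(\mathcal B)$ equal to $1$ near $p$. Choose $0<\delta\le d_0/4$ such that $\psi<-3\delta$ on $F\cap\operatorname{supp}\nabla\chi_1$.

Let $0\le\chi_2\in C^\infty(\mathbb R)$ equal $1$ near $(-\infty,0]$ and vanish on $[\delta\log2,\infty)$. Put
$$\chi=\chi_1\cdot\chi_2(\psi),\qquad f=\chi w .$$
Since $\psi\le0$ on $F\cap\mathcal B$, we have $\chi=\chi_1$ near $F\cap\mathcal B$. So the compact set $\operatorname{supp}\nabla\chi\cap\{\psi\ge-3\delta\}$ is disjoint from $F$. On this set $|w|+|\nabla w|=O(e^{-c\nu})$ for some $c>0$.

The function $(\partial_t^2+P)f=[\partial_t^2+P,\chi]w$ is supported in $\operatorname{supp}\nabla\chi$. Also $\psi\le\delta$ on $\operatorname{supp}\chi$. Hence (4.1) gives
$$\|e^{-\epsilon D_t^2/(2\tau)}e^{\tau\psi}f\|\le e^{-3\delta\tau+o(\nu)}+Ce^{\delta\tau-c\nu},\tag{4.2}$$
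where the term $o(\nu)$ does not depend on $\tau$.

**Low frequencies.** Let $N=\lfloor c\nu/8\rfloor$, and take $\tau=l/\delta$ with $N\le l\le2N$. Since $c\nu\ge4l$, the right side of (4.2) is at most $e^{-2l}$ for large $\nu$.

Fix $\beta>0$ so small that $\epsilon\delta\beta^2\nu^2\le2N^2$ for large $\nu$. Let $\Pi$ be the orthogonal projection onto time frequencies $|D_t|\le\beta\nu$. On these frequencies $\epsilon D_t^2/(2\tau)\le l$. Therefore
$$\|\Pi(e^{l\psi/\delta}f)\|\le e^{-l},\qquad N\le l\le2N.$$
Now set
$$\eta=\big(2e^{\psi/\delta}-e^{2\psi/\delta}\big)^N .$$
On $\operatorname{supp}\chi$ we have $e^{\psi/\delta}\le2$, so $0\le\eta\le1$ there. The binomial theorem gives
$$\|\Pi(\eta f)\|\le(2e^{-1}+e^{-2})^N\le(9/10)^N.\tag{4.3}$$

**High frequencies.** Let $h=e^{-\nu(t-t_0)^2}w$ for $x$ in the spatial projection of $\operatorname{supp}\chi$, and let $h=0$ for other $x$. The Fourier transform of $e^{-\nu(t-t_0)^2}e^{\pm i\omega t}$ at frequency $s$ has modulus $\sqrt{\pi/\nu}\,e^{-(s\mp\omega)^2/(4\nu)}$. Moreover,
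$$\omega^2+(s\mp\omega)^2/4\ge s^2/5 .$$
The spectral theorem therefore gives $\|\hat h(s,\cdot)\|_{L^2}\le Ce^{-s^2/(5\nu)}\|a\|$. Hence
$$\|(I-\Pi)h\|\le e^{-\beta^2\nu/5+o(\nu)}.\tag{4.4}$$

**Conclusion.** Both $\|h\|$ and $\|\eta f\|$ are at most $e^{o(\nu)}$. By (4.3) and (4.4), there is $c'>0$ such that
$$\int\eta\chi e^{-\nu(t-t_0)^2}|w|^2\,dy=\langle\Pi(\eta f),h\rangle+\langle\eta f,(I-\Pi)h\rangle=O(e^{-c'\nu}).$$
The function $2e^{\psi/\delta}-e^{2\psi/\delta}$ equals $1$ at $p$, and $N\le c\nu/8$. So the nonnegative weight $\eta\chi e^{-\nu(t-t_0)^2}$ is at least $e^{-c'\nu/2}$ on a small fixed neighbourhood of $p$. Thus $w$ is negligible at $p$. ∎

*Proof of Proposition 4.1.* Write $Z=Z(v)$ and $F=F(v)$.

Suppose first that $|t|<d(z,Z)$. Choose a cutoff $\chi$ supported away from $Z$ and equal to $1$ near $\{d(z,\cdot)\le|t|\}$. Then $\|\chi v\|_{L^2}$ is exponentially small. By finite speed of propagation, $w$ agrees with $\mathsf C(\cdot)(\chi v)$ near $(t,z)$. So $(t,z)\notin F$. This proves one inequality, and it settles the case $Z=\emptyset$.

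Conversely, let $x_0\in Z$, so that $(0,x_0)\in F$. For $\varepsilon>0$, let $p=(t_1,x_1)$ minimize
$$\Theta(t,x)=\sqrt{t^2+\varepsilon^2}+d(z,x)$$
over $F$. Suppose that $x_1\ne z$. Choose $z'\neq x_1$ close to $x_1$ on a minimizing geodesic from $z$ to $x_1$, and put
$$\tilde\Theta(t,x)=\sqrt{t^2+\varepsilon^2}+d(z,z')+d(z',x).$$
This function is smooth near $p$. It satisfies $\tilde\Theta\ge\Theta$ with equality at $p$, and $|\partial_t\tilde\Theta|<1=|d_x\tilde\Theta|$ there. Lemma 4.2 with $\phi=\tilde\Theta(p)-\tilde\Theta$ gives $p\notin F$, a contradiction.

Hence $x_1=z$, and $|t_1|\le\Theta(0,x_0)=\varepsilon+d(z,x_0)$. Let $\varepsilon\to0$ and minimize over $x_0\in Z$. ∎

## 5. Proof of Theorem B

Visibility is unchanged when a constant is added to $P$. If $P\ge1$ and $V$ is a nonempty open set, then
$$\|\phi\|_{L^2(V)}\ge e^{-C\omega}\|\phi\|_{L^2(M)}\qquad\text{whenever }P\phi=\omega^2\phi,\ \omega\geq 1.\tag{5.1}$$
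This classical bound follows from the elliptic interpolation inequality of [LR], applied to the solution $e^{s\omega}\phi$ of $(\partial_s^2-P)u=0$. The underlying Carleman estimate absorbs first order terms.

### 5.1. The two criteria for visibility

Assume $P\ge1$. Under (i), the bound (5.1) and Weyl's law give
$$\mathcal E_V(\Omega)\le C\varepsilon\,\Omega^{n+1}+o(\Omega^{n+1})$$
for every $\varepsilon>0$. So $P$ is visible from $V$.

We show that (ii) implies (i), using the averaging argument from the proof of quantum ergodicity. The set $\mathcal O\subset SM$ of vectors whose geodesics meet $V$ is open and has full measure. Given $\delta>0$, choose $b\in C^\infty(SM;[0,1])$ such that $\operatorname{supp}(1-b)\subset\mathcal O$ and the mean of $b^2$ is less than $\delta$. By compactness there are $\chi\in C_0^\infty(V;[0,1])$ and $s,c>0$ with
$$\frac1{2s}\int_{-s}^s\chi\circ\varphi_t\,dt\ge c(1-b^2).$$
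The number $\langle\chi\phi_l,\phi_l\rangle$ is unchanged if $\chi$ is conjugated by $e^{it\sqrt P}$. Egorov's theorem and Gårding's inequality therefore give
$$m_l^2\ge\langle\chi\phi_l,\phi_l\rangle\ge c\big(1-\|\operatorname{Op}(b)\phi_l\|^2\big)-o(1).$$
By the local Weyl law, the Cesàro means of $\|\operatorname{Op}(b)\phi_l\|^2$ converge to the mean of $b^2$. Hence $m_l^2\ge c/3$ outside a set of upper density at most $2\delta$. Since $\delta$ is arbitrary, (i) follows.

If the flow is ergodic, the nonempty open invariant set $\mathcal O$ has full measure. So (ii) holds for every $V$.

### 5.2. Matching the eigenspaces

For $P=-\Delta_g$, such matching maps also appear in [Y, §2].

Take the Laplace transform of (2.2), continue the resolvents meromorphically, and take residues. This shows that the eigenprojections of any $f\in C_0^\infty(\mathcal S)$ for the two operators agree on $\mathcal R$. That statement is unaffected by adding the same constant to both operators, so we may assume $P_j\ge1$. Let $\Pi^j_\omega$ be the orthogonal projection onto $E^j_\omega=\ker(P_j-\omega^2)$. Then
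$$\Pi^1_\omega f=\Pi^2_\omega f\ \text{ on }\mathcal R,\qquad f\in C_0^\infty(\mathcal S).\tag{5.2}$$

By (5.1), $\Pi^j_\omega$ maps $C_0^\infty(\mathcal S)$ onto $E^j_\omega$, and restriction to $\mathcal R$ is injective on $E^j_\omega$. So $\Pi^2_\omega f\mapsto\Pi^1_\omega f$ defines an isomorphism $K_\omega:E^2_\omega\to E^1_\omega$. It satisfies $K_\omega\phi=\phi$ on $\mathcal R$. Taking adjoints in its definition gives $K_\omega^*\phi=J\phi$ on $\mathcal S$, where $J=dV_{g_1}/dV_{g_2}$.

Eigenfunctions span a dense subspace of $C^\infty(M_j)$. Therefore $P_1=P_2$ on $\mathcal R$, and $P_2J=JP_1$ on $\mathcal S$. Comparing principal symbols gives $g_1=g_2$ on both sets, so $J=1$. Together with (5.1), this yields
$$K_\omega\phi=\phi\text{ on }\mathcal R,\qquad K_\omega^*\phi=\phi\text{ on }\mathcal S,\qquad\|K_\omega\|\le e^{C_0\omega}.\tag{5.3}$$

### 5.3. Transferring distance functions

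**Lemma 5.1.** *Suppose that $P_1$ is visible from $\mathcal R$, or that $P_2$ is visible from $\mathcal S$. Then for every $y\in M_2$ there is a nonempty closed set $Y\subset M_1$ with $d_1(\cdot,Y)=d_2(\cdot,y)$ on $\mathcal R$.*

*Proof.* Let $\mathcal E$ be the function appearing in the assumed visibility condition. Choose a sequence $\Omega\to\infty$ along which $\Omega^{-n-1}\mathcal E(\Omega)\to0$. Choose $\theta\to0$ so slowly that, with
$$\nu=\theta\Omega,\qquad\mu=\theta^3\Omega=\theta^2\nu,$$
we have $\mu\to\infty$ and $\mathcal E(\Omega)\le\mu^{n+1}$. Then at most $\mu^n$ indices $l$ satisfy both $\lambda_l\le\Omega^2$ and $m_l<e^{-\mu}$. Call these indices bad.

**There are few large singular values.** Suppose that $P_1$ is visible from $\mathcal R$, and let $\omega\le\Omega$. If $K_\omega\phi$ is orthogonal to the bad eigenfunctions in $E^1_\omega$, then
$$\|K_\omega\phi\|\le e^\mu\|K_\omega\phi\|_{L^2(\mathcal R)}=e^\mu\|\phi\|_{L^2(\mathcal R)}\le e^\mu\|\phi\|.$$
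The first inequality uses the orthogonality of the eigenbasis in $L^2(\mathcal R)$. If instead $P_2$ is visible from $\mathcal S$, the same argument applies to $K_\omega^*$, which has the same singular values as $K_\omega$.

In both cases, the min–max principle shows that the maps $K_\omega$ with $\omega\le\Omega$ have in total at most $\mu^n$ singular values larger than $e^\mu$. Consequently there are at most $\mu^n$ homogeneous linear conditions on $b\in L^2(M_2)$ which ensure that
$$\|K_\omega\Pi^2_\omega b\|\le e^\mu\|\Pi^2_\omega b\|\qquad\text{for all }\omega\le\Omega.\tag{5.4}$$

**A sequence concentrated at $y$.** In the ball of radius $\theta$ about $y$, place more than $\mu^n$ disjointly supported copies of a fixed bump function, rescaled to radius comparable to $\theta/\mu$. Their span contains a function $b$ with $\|b\|=1$ that satisfies (5.4). Since the supports are disjoint,
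$$\langle P_2b,b\rangle\le C(\mu/\theta)^2=C\theta^2\nu^2.$$

The sequence $u=e^{-2P_2/\nu}b$ is admissible. Jensen's inequality for the spectral measure of $b$ gives
$$\|u\|^2\ge e^{-4C\theta^2\nu}=e^{-o(\nu)}.$$
Since $M_2$ is compact, it follows that $Z(u)\ne\emptyset$. On the other hand,
$$u=\sqrt{\frac{\nu}{8\pi}}\int_{\mathbb R} e^{-\nu t^2/8}\cos(t\sqrt{P_2})\,b\,dt .$$
The support of $b$ shrinks to $y$. By finite speed of propagation, $u$ is negligible at every other point. Thus $Z(u)=\{y\}$.

**Transfer to $M_1$.** Define
$$a=\sum_\omega e^{-\omega^2/\nu}K_\omega\Pi^2_\omega b,\qquad v=e^{-P_1/\nu}a=\sum_\omega K_\omega\Pi^2_\omega u .$$
For $\omega>\Omega$ and small $\theta$ we have $\omega^2/\nu\ge\omega/\theta\ge C_0\omega$. So $e^{-\omega^2/\nu}\|K_\omega\|\le1$ for these $\omega$. Together with (5.4), this gives $\|a\|\le e^\mu=e^{o(\nu)}$. Hence $v$ is admissible.

By (5.3), $\cos(t\sqrt{P_1})v=\cos(t\sqrt{P_2})u$ on $\mathbb R\times\mathcal R$. So $F(v)$ and $F(u)$ agree over $\mathcal R$. Proposition 4.1, applied on both manifolds, gives
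$$d_1(z,Z(v))=d_2(z,y),\qquad z\in\mathcal R.$$
Take $Y=Z(v)$. It is nonempty because the right side is finite. ∎

Under (a) or (b), Lemma 5.1 applies both as stated and with the indices exchanged. Lemma 2.1 then gives an isometry $\Psi$ that fixes $\mathcal R$ and satisfies $r_{\Psi(x)}=r_x$.

By (2.2) and (2.3), $d_1(z,\operatorname{supp}f)=d_2(z,\operatorname{supp}f)$ for $z\in\mathcal R$ and $f\in C_0^\infty(\mathcal S)$. Shrinking the support shows that identified points of $\mathcal S$ have the same distance function on $\mathcal R$. By the injectivity in Lemma 2.1, $\Psi$ extends the identification of the source sets. This proves Theorem B. ∎

## 6. Proof of Theorem C

We use three known facts about Anosov geodesic flows.

1. The flow is ergodic [A].
2. Let $G=\mathbb R$ or $G=\mathbb R/2\pi\mathbb Z$, and let $f\in C^\infty(SM;\mathbb R)$. Suppose that a measurable map $u:SM\to G$ satisfies $u(\varphi_tv)-u(v)=\int_0^tf(\varphi_sv)\,ds$ on an invariant set of full measure. Then $u$ agrees almost everywhere with a smooth map. Continuity is Livšic's theorem [Li, W], and smoothness is proved in [LMM]. The smoothness statement extends to circle-valued maps, because a continuous circle-valued map differs from a smooth one by a real-valued function.
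3. A smooth function on $M$ that integrates to zero over every closed geodesic vanishes. A smooth one-form with this property is exact [DS].

By fact 1 and Theorem B, we may assume that the two systems have the same $(M,g,\mathcal S,\mathcal R)$. As in §5.2, assume $P_j\ge1$. Put
$$B_j=\sqrt{P_j},\qquad \mathsf U_j(t)=e^{-itB_j},\qquad A=A_1-A_2,\qquad q=q_1-q_2.$$

**Integrals along geodesics from $\mathcal S$ to $\mathcal R$.** The operator $W(t)=\mathsf U_1(-t)\mathsf U_2(t)$ is pseudodifferential of order zero, and
$$W'(t)=i\,\mathsf U_1(-t)(B_1-B_2)\mathsf U_1(t)\,W(t),\qquad W(0)=I.$$
We have $B_1(B_1-B_2)+(B_1-B_2)B_2=P_1-P_2$. So $B_1-B_2$ has order zero, with principal symbol $A(v)$ on $SM$. If $A=0$, it has order $-1$, with principal symbol $q/2$ on $SM$. Egorov's theorem gives
$$\sigma_0(W(t))=\exp\Big(i\int_0^tA\circ\varphi_s\,ds\Big),$$
and, if $A=0$,
$$\sigma_{-1}(W(t)-I)=\frac i2\int_0^tq\circ\varphi_s\,ds .$$

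Let $\chi\in C_0^\infty(\mathcal R)$ and $\chi'\in C_0^\infty(\mathcal S)$. By (5.2), for all $t\in\mathbb R$,
$$\mathsf U_1(-t)\chi\mathsf U_1(t)\,(W(t)-I)\,\chi'=\mathsf U_1(-t)\,\chi\,(\mathsf U_2(t)-\mathsf U_1(t))\,\chi'=0 .$$
Taking principal symbols, we obtain
$$\int_0^tf(\varphi_sv)\,ds=0\text{ in }G\quad\text{whenever $v$ lies over $\mathcal S$ and $\varphi_tv$ lies over $\mathcal R$}.\tag{6.1}$$
This holds for $(f,G)=(A,\mathbb R/2\pi\mathbb Z)$. If $A=0$, it also holds for $(f,G)=(q,\mathbb R)$.

**A smooth primitive.** Assume (6.1). Let $\mathcal O$ be the set of vectors whose geodesics meet both $\mathcal S$ and $\mathcal R$. It is open and invariant, and it has full measure. Along an orbit in $\mathcal O$, the integral of $f$ between any two visits to $\mathcal S\cup\mathcal R$ vanishes in $G$. Therefore
$$u(v)=\int_t^0f(\varphi_sv)\,ds,\qquad\text{where $\varphi_tv$ lies over }\mathcal S\cup\mathcal R,$$
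is a well-defined continuous map $\mathcal O\to G$. By fact 2 it extends to a smooth map on $SM$. The extension satisfies $Xu=f$, and $u=0$ over $\mathcal S\cup\mathcal R$.

**The magnetic potential.** Take $f=A$. Then $du$ is a closed real one-form on $SM$.

Let $\pi:SM\to M$ be the projection. The map $\pi^*:H^1(M;\mathbb R)\to H^1(SM;\mathbb R)$ is onto. For $n\ge3$ this holds because the fibres are simply connected. For $n=2$ it holds because an Anosov surface has nonzero Euler characteristic, so the fibre is torsion in $H_1(SM)$.

We can thus write $du=\pi^*\alpha+dh$, with $\alpha$ closed and $h\in C^\infty(SM;\mathbb R)$. Then $Xh=(A-\alpha)(v)$. By fact 3, $A-\alpha=dh_0$ for a smooth function $h_0$ on $M$. The function $h-h_0\circ\pi$ is invariant under the flow, and hence constant. It follows that $du=\pi^*A$.

The fibres are connected, so $u=u_0\circ\pi$ with $du_0=A$. Put $\kappa=e^{-iu_0}$. Then $|\kappa|=1$, $\kappa=1$ on $\mathcal S\cup\mathcal R$, and $A_1=A_2+i\kappa^{-1}d\kappa$.

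**The electric potential.** Replace $P_2$ by $\kappa P_2\kappa^{-1}$. This preserves the data and makes $A=0$. Taking $f=q$, we obtain a smooth real function $u$ with $Xu=q$. So $q$ integrates to zero over every closed geodesic, and fact 3 gives $q=0$. ∎

## 7. Examples

**Example 7.1: geometric control does not imply (A2).** Let $M$ contain a ball $\{s\le10\}$ with metric $ds^2+f(s)^2g_{\mathbb S^{n-1}}$. Here $f'>0$, $f(s)=s$ near $0$, and $f(s)=s/4$ for $s\ge1$. Let $\mathcal R$ be the complement of this ball.

The function $\int_0^sf$ has Hessian $f'g>0$. So geodesics leave the ball in bounded time, and (A1) holds.

Take a point at radius $s$ close to $2$. Its distance within the ball to a given boundary point is
$$(100+s^2-20s\cos\alpha)^{1/2},$$
where $\alpha\in[0,\pi/4]$ is one quarter of their angular distance. Indeed, this is the distance in the exact cone and is less than $9$, whereas paths entering $\{s\le1\}$ are longer than $9$.

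This expression decreases with $s$. So moving the point radially outwards brings it closer to every point of $\partial\mathcal R$, and hence to every point of $\mathcal R$. Thus (A2) fails.

**Example 7.2: limits of uniqueness.** We use a reflection argument familiar in one dimension. For other counterexamples based on separation of variables, see [DKN, Y].

On the unit sphere $\mathbb S^n$, $n\ge1$, let
$$\mathcal R=\{x_0>\varepsilon\},\qquad\mathcal S=\{x_0<-\varepsilon\},\qquad0<\varepsilon<1.$$
Let $\rho$ be the reflection $x_0\mapsto-x_0$. Take a real function $Q\in C_0^\infty(-\varepsilon,\varepsilon)$ that is not even. Put $A_1=A_2=0$, $q_1=Q(x_0)$ and $q_2=q_1\circ\rho$.

Separation of variables gives a real orthonormal eigenbasis of $P_1$ of the form $\phi=a(x_0)Y$. Here $Y$ is a spherical harmonic on $\mathbb S^{n-1}$, or an even or odd function on $\mathbb S^0$ if $n=1$. The functions $\phi\circ\rho$ form an eigenbasis of $P_2$ with the same eigenvalues.

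On the cap $\mathcal R$, both $\phi$ and $\phi\circ\rho$ solve the same equation, have angular part $Y$, and are regular at the pole. So $\phi\circ\rho=c\phi$ on $\mathcal R$ for some $c\ne0$. Reflecting gives $\phi\circ\rho=c^{-1}\phi$ on $\mathcal S$. Hence
$$\phi(\rho x)\phi(\rho y)=\phi(x)\phi(y),\qquad x\in\mathcal R,\ y\in\mathcal S,$$
and $\Lambda_1^\infty=\Lambda_2^\infty$. The systems are not equivalent, because $q_1\ne q_2$ and an isometry fixing $\mathcal R$ pointwise is the identity. There are three consequences.

- For $n=1$, geometric control holds. So the assumption $n\ge2$ in Theorem A is necessary.
- For $n\ge2$, Theorem A applies to every cap $\mathcal R$ larger than a hemisphere, while uniqueness can fail for every cap smaller than a hemisphere.
- The product of the one-dimensional example with a flat torus is a counterexample on a flat torus of any dimension $n\ge2$. There almost every geodesic meets both $\mathcal S$ and $\mathcal R$. So "isometric" cannot be replaced by "equivalent" in Theorem B.
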